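\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\cvol}{\mathrm{cvol}}
\newcommand{\dv}{\mathrm{div}}

\def\cqfd{\mbox{}\nolinebreak\hfill$\Box$\medbreak\par}
\newenvironment{pf}{\noindent\textbf{Proof:}}{\cqfd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}{Definition}[section]

\title[Trace fields of ball quotients]{Finiteness of trace fields for
  ball quotients that are not of general type}
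\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that, for fixed $n\geq 2$ and $d$, only finitely many number
fields of degree $d$ are trace fields of lattices in $PU(n,1)$ whose
quotient is not of general type. The lattices may be non-arithmetic,
and may have torsion and cusps. More generally, the lattices with
bounded non-arithmeticity index whose quotient has bounded canonical
volume lie, up to conjugacy, in finitely many arithmetic groups.
\end{abstract}

\maketitle

\section{Introduction}

Non-arithmetic lattices in $PU(n,1)$, $n\geq 2$, are hard to come
by. The work of Mostow~\cite{mostow}, Deligne and
Mostow~\cite{delignemostow}, and Deraux, Parker and
Paupert~\cite{dpp} gives 22 commensurability classes in $PU(2,1)$, and
a further example was recently found by Yu~\cite{yu}. Two classes in
$PU(3,1)$ appear in the literature~\cite{delignemostow,deraux3}, and
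none in higher dimension. It is not known whether the number of
classes is finite, for any $n\geq 2$.

The algebro-geometric constructions follow a common pattern. One
starts with a simple variety, chooses a divisor with weights, performs
a birational modification, and shows that the resulting orbifold is a
quotient of the complex hyperbolic space $\H^n$. The starting point is
a projective space, or a finite quotient of it,
in~\cite{delignemostow,bhh,chl,derauxklein}. It is an Abelian surface
in~\cite{hirzabelian}. Deraux~\cite{derauxabelian} used a finite
quotient of an Abelian surface with complex multiplication by
$\Z[i\sqrt2]$, and obtained three non-arithmetic lattices with
quadratic trace fields.

There are infinitely many Abelian surfaces with complex
multiplication, and each of them carries branch divisors of
arbitrarily large complexity. The trace field is the most basic
commensurability invariant, so it is natural to ask the following.
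\begin{enumerate}[(i)]
\item Can constructions of this kind produce infinitely many real
  quadratic trace fields, or infinitely many trace fields of some
  other given degree?
\item Does it help to start from some other variety?
\end{enumerate}
We answer both questions in the negative. No assumption is made on the
branch divisor, its singularities, its weights, or the birational
modification.

\begin{thm}\label{thm:baby}
  Let $n\geq 2$ and $d\geq 1$. Only finitely many number fields of
  degree $d$ occur as the trace field of a lattice $\Gamma\subset
  PU(n,1)$ such that $\Gamma\backslash\H^n$ is not of general type.
\end{thm}

Here and below, birational invariants of $X=\Gamma\backslash\H^n$ are
those of a smooth projective variety $Y$ birational to $X$, so they
ignore the orbifold structure. We will use the \emph{canonical volume}
$$
\cvol(X)=\limsup_{j\to\infty}\ \frac{n!}{j^n}\, h^0(Y,jK_Y),
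$$
which is zero exactly when $X$ is not of general type.

The \emph{non-arithmeticity index} $\ind(\Gamma)$ is the number of
non-trivial Galois conjugates of $\Gamma$ that are unbounded
(see~\cite{dpp}). It is less than the degree of the trace field, and
it is zero exactly when $\Gamma$ is arithmetic. Every lattice is
contained in a natural arithmetic group defined over its trace field,
which we call its \emph{arithmetic hull} (see
Definition~\ref{dfn:hull}). The hull is a lattice in a product of
$\ind(\Gamma)+1$ non-compact simple groups. Theorem~\ref{thm:baby} is
a special case of the following.

\begin{thm}\label{thm:hulls}
  Let $n\geq 2$ and $b,r\geq 0$. The lattices $\Gamma\subset PU(n,1)$
  such that
  $$
  \cvol(\Gamma\backslash\H^n)\leq b\quad\textrm{and}\quad\ind(\Gamma)\leq r
  $$
  have only finitely many arithmetic hulls, up to conjugacy. In
  particular they have only finitely many trace fields.
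\end{thm}

For instance, the first condition holds for all ball quotients
birational to a given variety, for a suitable $b$. For $r=0$, the
theorem says that the arithmetic lattices whose quotient has canonical
volume at most $b$, congruence or not, fall into finitely many
commensurability classes. Without a bound on the index, we still get
the following restriction.

\begin{thm}\label{thm:house}
  Let $n\geq 2$ and $b\geq 0$. There is a constant $C$ with the
  following property. If $\Gamma\subset PU(n,1)$ is a lattice with
  $\cvol(\Gamma\backslash\H^n)\leq b$, then its trace field has degree
  at most $C(\ind(\Gamma)+1)$, and is generated by at most $C$
  algebraic integers all of whose conjugates lie in $[-C,C]$.
\end{thm}

Behind these statements is a geometric fact: a complicated trace field
forces most of the quotient to have large injectivity radius. We write
$X_{\leq R}$ for the image in $X$ of the set of points that some
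non-trivial element of $\Gamma$ moves by a distance at most $R$.

\begin{thm}\label{thm:bs}
  Let $\Gamma_i\subset PU(n,1)$, $n\geq 2$, be a sequence of lattices
  with bounded non-arithmeticity index and pairwise non-conjugate
  arithmetic hulls. Then the quotients $X_i$ converge to $\H^n$ in the
  sense of Benjamini and Schramm, that is, for every $R>0$,
  $$
  \mathrm{vol}((X_i)_{\leq R})/\mathrm{vol}(X_i)\longrightarrow 0.
  $$
\end{thm}

The method also applies to \emph{equilateral triangle groups}, that
is, subgroups of $PU(2,1)$ generated by a complex reflection $R_1$ and
a regular elliptic element $J$ of order 3. These include the Mostow
groups and the sporadic groups $\Sc(p,\tau)$
of~\cite{dpp,derauxabelian}. The search for lattices among them
in~\cite{parkerpaupert,dpp} assumes that certain short words, such as
$R_1J$ and $R_1JR_1J^{-1}$, are not loxodromic. We need no such
assumption.

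\begin{thm}\label{thm:triangle}
  For every $r$, there are only finitely many conjugacy classes of
  equilateral triangle groups that are lattices of non-arithmeticity
  index at most $r$.
\end{thm}

The earlier finiteness results in this direction that we know of
concern arithmetic groups. For ball quotients defined over imaginary
quadratic fields, see the work of Maeda~\cite{maeda}, of Horinaga,
Maeda and Yamauchi~\cite{hmy}, and of Maeda and
Ohara~\cite{maedaohara}; for orthogonal modular varieties, see
Ma~\cite{ma}. These papers rely on volume formulas that are not
available for non-arithmetic lattices. Benjamini--Schramm convergence
for arithmetic lattices is due to Fr\c{a}czyk, Hurtado and
Raimbault~\cite{fhr1,fhr2}.

From~\cite{fhr1} we borrow the use of Breuillard's height
gap~\cite{breuillard}, and of the Borel density theorem for invariant
random subgroups~\cite{7s}. The height gap was applied to
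semi-arithmetic Fuchsian groups in~\cite{bcdt}. Our substitute for
arithmeticity is the variation of Hodge structure attached to a
lattice by Baldi and Ullmo~\cite{baldiullmo}. As in Deligne's
finiteness theorem~\cite{deligne}, it bounds the Galois conjugates of
traces.

Two further ingredients are needed. The first is that every Zariski
dense subgroup of $\Gamma$ has the same trace field as $\Gamma$
(Proposition~\ref{prop:field}), so the trace field can be read off
from a small piece of the quotient. This is modeled on known
properties of Fuchsian groups with a modular embedding and of Veech
groups~\cite{ssw,kenyonsmillie}. In real hyperbolic geometry, by
contrast, gluing pieces together can enlarge the trace
field~\cite{mila}. The second ingredient is a lower bound for the
canonical volume in terms of the thick part
(Proposition~\ref{prop:volume}), which is uniform in the singularities
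and the cusps.

We do not settle the finiteness of the set of non-arithmetic
commensurability classes, even for rational quotients. What
Theorem~\ref{thm:hulls} shows is that an infinite family with bounded
canonical volume must either have unbounded index, or contain
infinitely many classes inside one arithmetic group. Note that the
word ``hulls'' cannot be replaced by ``lattices'' in that theorem,
since one can pull back the example in~\cite{hirzabelian} by
isogenies. Our constants are not effective.

\section{Basic facts on complex hyperbolic lattices}\label{sec:basic}

Throughout the paper $n\geq 2$, and $\H^n$ is the unit ball in $\C^n$,
with its invariant metric of holomorphic sectional curvature $-1$. We
write $G=PU(n,1)$, we denote by $\g$ its Lie algebra, and we set
$N=\dim\g$ and $m=N^2$.

We view $G$ as a subgroup of $GL(\g)$ by means of the adjoint
representation, which is absolutely irreducible, and all traces are
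taken in that representation. The group $G$ is the group of real
points of a connected, absolutely simple algebraic group, and Zariski
density refers to this real algebraic structure. Every automorphism of
the Lie group $G$ is induced by an isometry of $\H^n$.

\subsection{Trace fields}

The trace field $k(\Delta)$ of a subgroup $\Delta\subset G$ is the
field generated by the traces of its elements.

A subgroup $\Delta$ is Zariski dense if and only if it spans
$\End(\g)$. One direction is Burnside's theorem. Conversely, if
$\Delta$ spans $\End(\g)$, the Lie algebra of its Zariski closure is
$0$ or $\g$. It cannot be $0$, since a finite group preserves a Cartan
decomposition of $\g$.

\begin{dfn}
  A \emph{marking} is a tuple $(\gamma_1,\dots,\gamma_m)$ of elements
  of $G$, with $\gamma_1=1$, that is a basis of $\End(\g)$. Its
  \emph{trace parameters} are the numbers
  $t_{ijl}=\tr(\gamma_i\gamma_j\gamma_l)$.
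\end{dfn}

\begin{prop}\label{prop:marking}
  Let $\Delta$ be the group generated by a marking, and let $K$ be the
  field generated by its trace parameters.
  \begin{enumerate}
  \item The coordinates of $g\in\End(\g)$ in the basis $(\gamma_i)$
    are $K$-linear combinations of the numbers $\tr(g\gamma_j)$, with
    coefficients that depend only on the trace parameters.
  \item The space $\sum K\gamma_i$ is a $K$-algebra containing
    $\Delta$, and $k(\Delta)=K$.
  \item Two markings with the same trace parameters are conjugate by
    an isometry of $\H^n$.
  \end{enumerate}
\end{prop}

\begin{pf}
  The trace form on $\End(\g)$ is non-degenerate, and its Gram matrix
  is $(t_{ij1})$. This gives~(1). Applying~(1) to
  $g=\gamma_i\gamma_j$, we see that $\sum K\gamma_i$ is an algebra
  whose structure constants are determined by the trace parameters. It
  is finite-dimensional, so it contains each $\gamma_i^{-1}$, and~(2)
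  follows.

  If $(\gamma'_i)$ has the same trace parameters, then
  $\gamma_i\mapsto\gamma_i'$ extends to an algebra automorphism of
  $\End(\g)$. It maps one Zariski dense subgroup of $G$ onto another,
  so it restricts to an automorphism of $G$.
\end{pf}

\subsection{Galois conjugates and the arithmetic hull}

Let $\Gamma\subset G$ be a lattice, and write $k=k(\Gamma)$. By local
rigidity, $k$ is a number field. By a theorem of
Vinberg~\cite{vinberg}, finite index subgroups of $\Gamma$ have the
same trace field, and $\Gamma$ preserves a $k$-form $\g_k$ of
$\g$. This gives a $k$-form $\Gb$ of $G$ with
$\Gamma\subset\Gb(k)$. For an embedding $\sigma$ of $k$, we write
$\g^\sigma$, $\Gb^\sigma$ and $\gamma^\sigma$ for the corresponding
Galois conjugates.

The following is proved in~\cite{baldiullmo} (see Theorem~1.3.1 there
and the discussion that follows it), using results of
Simpson~\cite{simpson} and of Esnault and Groechenig~\cite{eg}.

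\begin{thm}\label{thm:vhs}
  The field $k$ is totally real, and the traces of the elements of
  $\Gamma$ lie in its ring of integers $\Oc_k$. There is a
  torsion-free subgroup $\Gamma_0\subset\Gamma$ of finite index that
  preserves an $\Oc_k$-lattice in $\g_k$, such that the associated
  local system on $X_0=\Gamma_0\backslash\H^n$ underlies a polarized
  $\Z$-variation of Hodge structure. Over $\R$, this variation is a
  direct sum of weight zero variations with fibers $\g^\sigma$. Its
  algebraic monodromy group and its generic Mumford--Tate group are
  both equal to $\Res_{k/\Q}\Gb$.
\end{thm}

Each group $\Gb^\sigma(\R)$ has a Lie algebra of the form
$\mathfrak{su}(p,q)$ with $p+q=n+1$. By definition, $\ind(\Gamma)$ is
the number of $\sigma\neq \mathrm{id}$ for which this group is not
compact. We denote by $\Phi_\sigma:\H^n\to D_\sigma$ the period map of
the summand $\g^\sigma$. Here $D_\sigma$ is an open orbit of
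$\Gb^\sigma(\R)^\circ$ in a flag variety $\check D_\sigma$.

Choose a marking $(\gamma_i)$ in $\Gamma$, and let $\Oc_k[\Gamma]$ be
the $\Oc_k$-span of $\Gamma$ in $\End(\g)$. By
Proposition~\ref{prop:marking}(1) and the integrality of traces,
\begin{equation}\label{eq:order}
  \sum\Oc_k\gamma_i\ \subset\ \Oc_k[\Gamma]\ \subset\
  \Big\{g\in\sum k\gamma_i\ :\ \tr(g\gamma_j)\in\Oc_k\textrm{ for all }j\Big\}.
\end{equation}
The module on the left has finite index in the one on the right. In
particular, $\Oc_k[\Gamma]$ is an order in the algebra $\sum
k\gamma_i$.

\begin{dfn}\label{dfn:hull}
  The \emph{arithmetic hull} of $\Gamma$ is
  $\Lambda(\Gamma)=G\cap\Oc_k[\Gamma]$.
\end{dfn}

Since elements of $G$ have determinant one, $\Lambda(\Gamma)$ is the
stabilizer of $\Oc_k[\Gamma]$ for the action of $\Gb(k)$ by left
multiplication. It is therefore an arithmetic subgroup of $\Gb(k)$. It
contains $\Gamma$, and its trace field is $k$.

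\subsection{Compactification}\label{sec:compactification}

Let $\omega$ be the Chern form of the canonical bundle of $\H^n$,
which is a positive multiple of the K\"ahler form. For a measurable
subset $A$ of $X=\Gamma\backslash\H^n$, we write
$v(A)=\int_A\omega^n$.

Let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite
index. The manifold $X'=\Gamma'\backslash\H^n$ has a smooth projective
toroidal compactification $\overline{X}{}'$, whose boundary $D$ is a
smooth divisor (empty if $\Gamma$ is cocompact). The action of
$\Gamma/\Gamma'$ extends to $\overline{X}{}'$. The divisor
$K_{\overline{X}{}'}+D$ is nef, and its top self-intersection is
$v(X')$. For these facts, see~\cite{mumford,mok,btcusps}.

Near $D$, there are local coordinates $(z_1,\dots,z_{n-1},q)$ with
$D=\{q=0\}$, in which the hyperbolic volume form is comparable to
\begin{equation}\label{eq:cusp}
  \big|\log|q|\big|^{-(n+1)}\,|e|^2,\qquad\textrm{where }
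  e=dz_1\wedge\dots\wedge dz_{n-1}\wedge\frac{dq}{q}.
\end{equation}

\section{Trace fields of Zariski dense subgroups}\label{sec:conjugates}

In this section $\Gamma$ is a lattice, and we keep the notation of
Theorem~\ref{thm:vhs}. We start with the estimate that underlies
Deligne's finiteness theorem~\cite{deligne}.

\begin{prop}\label{prop:growth}
  There is a constant $c$, depending only on $n$, with the following
  property. For every $\sigma$, every norm on $\End(\g^\sigma)$ and
  every $x\in\H^n$, there is a constant $A$ such that
  $$
  \|\gamma^\sigma\|\leq A\,e^{c\,d(x,\gamma x)}\quad\textrm{for all }\gamma\in\Gamma.
  $$
  In particular, $|\sigma(\tr\,\gamma)|\leq N e^{c\,d(x,\gamma x)}$.
\end{prop}

\begin{pf}
  The period map $\Phi_\sigma$ is holomorphic and horizontal. By the
  Schwarz lemma for period domains (see~\cite[\S3]{schmid}), applied
  to each complex geodesic of $\H^n$, it is Lipschitz. The constant
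  depends only on $D_\sigma$ and its horizontal distribution, and
  there are finitely many possibilities for these once $n$ is fixed.

  Projecting to the symmetric space of $\Gb^\sigma(\R)$ and using
  equivariance, we get the first estimate for $\gamma\in\Gamma_0$. It
  extends to the finitely many cosets of $\Gamma_0$ after increasing
  $A$. Applying it to the powers of $\gamma$, we see that the spectral
  radius of $\gamma^\sigma$ is at most $e^{c\,d(x,\gamma x)}$.
\end{pf}

Next we use the Ax--Schanuel theorem of Bakker and
Tsimerman~\cite{btas} (see also~\cite[\S4]{bku}). In our setting it
reads as follows. Let $\check D=\prod\check D_\sigma$, and let
$W\simeq\H^n$ be the image in $X_0\times\check D$ of the graph of
$(\Phi_\sigma)_\sigma$.

\begin{thm}\label{thm:as}
  Let $V\subset X_0\times\check D$ be an irreducible algebraic
  subvariety, and let $U$ be an irreducible analytic component of
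  $V\cap W$. Suppose that the codimension of $U$ in $W$ is less than
  the codimension of $V$ in $X_0\times\check D$. Then the projection
  of $U$ to $X_0$ lies in an irreducible subvariety whose algebraic
  monodromy group is strictly smaller than that of $X_0$.
\end{thm}

\begin{prop}\label{prop:holomorphic}
  Suppose that $\Gb^\sigma(\R)$ is isomorphic to $G$, and identify the
  two groups. Then there is a holomorphic or antiholomorphic map
  $f:\H^n\to\H^n$ such that $f(\gamma x)=\gamma^\sigma f(x)$ for all
  $\gamma\in\Gamma_0$.
\end{prop}

\begin{pf}
  At each point $x$, the Hodge decomposition of $\g^\sigma$ is given
  by a homomorphism $U(1)\to PU(n,1)$ that sends $-1$ to a Cartan
  involution. Lifting it to $U(n,1)$, we get an orthogonal grading
  $\C^{n+1}=\bigoplus E^j$. After shifting the indices, $E^0$ is a
  negative line and all other pieces of even degree vanish. We define
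  $f(x)=E^0$; this map is equivariant.

  The subspaces $\Fc^j=\bigoplus_{i\geq j}E^i$ depend holomorphically
  on $x$. By Griffiths transversality, the derivative of $\Fc^j$ in a
  direction $\xi$ is a map $\theta_j(\xi):E^j\to E^{j-1}$. If
  $\theta_j$ vanishes identically, then $\Fc^j$ is constant and
  invariant under a Zariski dense group, so it is $0$ or
  $\C^{n+1}$. This applies to $j=2$ and $j=-1$, hence
  $$
  \C^{n+1}=E^1\oplus E^0\oplus E^{-1}.
  $$
  If $\theta_1\equiv 0$, then $E^0=\Fc^0$ and $f$ is holomorphic. If
  $\theta_0\equiv 0$, then $(E^0)^\perp=\Fc^1$ and $f$ is
  antiholomorphic.

  Suppose that neither holds. On a non-empty open set $\Omega$, both
  $\theta_1$ and $\theta_0$ are non-zero. At a point of $\Omega$, pick
  $\xi_0$ such that $\theta_1(\xi_0)\neq0$ and
  $\theta_0(\xi_0)\neq0$. The integrability condition for the Higgs
  field gives
  $$
  \theta_0(\xi)\theta_1(\xi_0)=\theta_0(\xi_0)\theta_1(\xi)\quad\textrm{for all }\xi.
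  $$
  Since $E^0$ is a line, the pair $(\theta_1(\xi),\theta_0(\xi))$ is a
  scalar multiple of $(\theta_1(\xi_0),\theta_0(\xi_0))$. Thus
  $\Phi_\sigma$ has rank one on $\Omega$.

  Choose a Hodge generic point $x\in\Omega$. Let $V\subset
  X_0\times\check D$ be defined by requiring that the $\check
  D_\sigma$-coordinate be $\Phi_\sigma(x)$. It has codimension
  $\dim\check D_\sigma\geq n\geq 2$, whereas the component of $V\cap
  W$ through $x$ has codimension one in $W$. By Theorem~\ref{thm:as},
  the image of $x$ lies in an irreducible subvariety $Z\subset X_0$,
  of dimension at least $n-1>0$, whose algebraic monodromy group is a
  proper subgroup of $\Res_{k/\Q}\Gb$.

  Since $x$ is Hodge generic, the generic Mumford--Tate group of $Z$
  is $\Res_{k/\Q}\Gb$. By Andr\'e's theorem~\cite{andre}, the
  algebraic monodromy group of $Z$ is normal in it, hence trivial,
  because $\Res_{k/\Q}\Gb$ is $\Q$-simple. As $\Gamma_0$ is
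  torsion-free, the map from a desingularization of $Z$ to $X_0$ then
  lifts to the ball. This is impossible, since bounded holomorphic
  functions on a connected quasi-projective manifold are constant.
\end{pf}

\begin{prop}\label{prop:field}
  Every Zariski dense subgroup $\Delta\subset\Gamma$ satisfies
  $k(\Delta)=k$.
\end{prop}

\begin{pf}
  We may shrink $\Delta$, so we assume it is generated by a marking
  $(\gamma_i)$ contained in $\Gamma_0$. Write $K=k(\Delta)$. Since $k$
  is totally real, it is enough to show that an embedding
  $\sigma:k\to\R$ that fixes $K$ is the identity.

  By Proposition~\ref{prop:marking}, the formula $\sum
  c_i\gamma_i\mapsto\sum\sigma(c_i)\gamma_i$ defines a ring
  homomorphism on $\sum k\gamma_i$, which fixes $\Delta$ and acts on
  traces by $\sigma$. As the Zariski closure of $\Delta$, the group
  $G$ is defined over $K$ in the coordinates $c_i$. So the formula
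  identifies $\Gb^\sigma(\R)$ with $G$, in such a way that
  $\gamma^\sigma=\gamma$ for all $\gamma\in\Delta$. The map $f$ of
  Proposition~\ref{prop:holomorphic} then commutes with $\Delta$. By
  the Schwarz--Pick lemma, it does not increase distances.

  Let $\gamma\in\Delta$ be loxodromic, and let $a:\R\to\H^n$ be its
  axis, parametrized by arc length. The axis is the set where
  $d(x,\gamma x)$ is minimal, so $f$ maps it into itself. A
  1-Lipschitz map $\R\to\R$ that commutes with a non-trivial
  translation is a translation, so $f(a(t))=a(t+s)$ for some $s$.

  The group $\Delta$ is discrete and non-elementary, so it contains
  two loxodromic elements whose axes $a,a'$ have no common
  endpoint. Let $s,s'$ be the corresponding shifts. For each of the
  four choices of signs, the quantity $d(a(t),a'(t'))-|t|-|t'|$ has a
  finite limit as $t\to\pm\infty$ and $t'\to\pm\infty$. The inequality
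  $$
  d(a(t+s),a'(t'+s'))\leq d(a(t),a'(t'))
  $$
  therefore gives $\pm s\pm s'\leq 0$ for all signs. Hence $s=s'=0$,
  and $f$ has a fixed point.

  The fixed point set of the holomorphic map $f\circ f$ is the
  intersection of the ball with a complex affine subspace
  (see~\cite[Theorem~8.2.3]{rudin}). It is non-empty and
  $\Delta$-invariant, so it is the whole ball. Thus $f$ is its own
  inverse, and it is an isometry. An isometry that commutes with a
  Zariski dense group is trivial, so $f$ is the identity. It follows
  that $\gamma^\sigma=\gamma$ for all $\gamma\in\Gamma_0$, so $\sigma$
  fixes $k(\Gamma_0)=k$.
\end{pf}

\section{Statement of the main result}\label{sec:statement}

For $x\in\H^n$, let $\Gamma_R(x)$ be the subgroup of $\Gamma$
generated by the elements $\gamma$ with $d(x,\gamma x)<R$.

\begin{dfn}
  The \emph{Zariski radius} $\varrho(\Gamma)$ is the infimum of the
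  numbers $R$ such that $\Gamma_R(x)$ is Zariski dense for some
  $x\in\H^n$.
\end{dfn}

The main result says that a large Zariski radius constrains the
geometry of the quotient, and that a small one constrains the
arithmetic of the lattice.

\begin{thm}\label{thm:main}
  Fix $n\geq 2$. Below, $\Gamma$ denotes a lattice in $PU(n,1)$, with
  trace field $k$ and quotient $X$.
  \begin{enumerate}
  \item For every $\eta>0$ and $R_0>0$, there is an $R$ such that
    $\varrho(\Gamma)\geq R$ implies
    $$
    v(X_{\leq R_0})\leq\eta\, v(X)\quad\textrm{and}\quad\cvol(X)\geq(1-\eta)\,v(X).
    $$
  \item There is a constant $C$ such that, whenever
    $\varrho(\Gamma)<R$, the field $k$ is generated by at most $C$
    algebraic integers whose conjugates have absolute value at most
    $Ce^{CR}$, and
    $$
    [k:\Q]\leq CR\,(\ind(\Gamma)+1).
    $$
  \item For every $R$ and $r$, the lattices with $\varrho(\Gamma)<R$
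    and $\ind(\Gamma)\leq r$ have only finitely many arithmetic hulls,
    up to conjugacy. Those that satisfy $\Gamma=\Gamma_R(x)$ for some
    $x$ form finitely many conjugacy classes.
  \end{enumerate}
\end{thm}

Let us deduce the first four theorems of the introduction. Suppose
$\cvol(X)\leq b$. By Wang's finiteness theorem~\cite{wang}, only
finitely many conjugacy classes of lattices in $G$ have $v(X)\leq
2b$. For all the others $\cvol(X)<\frac12v(X)$, so $\varrho(\Gamma)$
is bounded, by part~(1). In either case $\varrho(\Gamma)$ is bounded
in terms of $n$ and $b$, so parts~(2) and~(3) give
Theorems~\ref{thm:house} and~\ref{thm:hulls}. Theorem~\ref{thm:baby}
follows by taking $b=0$ and $r=d-1$.

In the situation of Theorem~\ref{thm:bs}, part~(3) shows that
$\varrho(\Gamma_i)\to\infty$, and part~(1) gives the conclusion.

\section{Proof of the main result}

We first prove parts~(2) and~(3) of Theorem~\ref{thm:main}. Part~(1)
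is the combination of Propositions~\ref{prop:thin}
and~\ref{prop:volume} below.

\subsection{Bounded Zariski radius}

Suppose $\varrho(\Gamma)<R$. Choose $x$ such that $\Gamma_R(x)$ is
Zariski dense, and let
$$
S=\{\gamma\in\Gamma:d(x,\gamma x)<R\}.
$$
This is a finite symmetric set containing $1$. The linear spans of the
product sets $S^j$ increase strictly until they fill $\End(\g)$, so
$S^m$ contains a marking $(\gamma_i)$.

By Propositions~\ref{prop:marking}(2) and~\ref{prop:field}, the $m^3$
trace parameters of this marking generate $k$. They are algebraic
integers, and they are traces of elements of $S^{3m}$, so
Proposition~\ref{prop:growth} gives
\begin{equation}\label{eq:house}
  |\sigma(t_{ijl})|\leq Ne^{3cmR}\quad\textrm{for every }\sigma.
\end{equation}

To bound the degree, we use a basis of $\g_k$ to view $\Gamma$ as a
subgroup of $GL_N(k)$. The normalized height of a finite subset
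$S\subset GL_N(k)$ is
$$
\hat h(S)=\lim_{j\to\infty}\ \frac{1}{j\,[k:\Q]}\sum_{\nu}n_\nu\,
\log^+\max_{\gamma\in S^j}\|\gamma\|_\nu,
$$
where $\nu$ runs over the places of $k$, $n_\nu$ is the local degree,
and $\|\cdot\|_\nu$ is the standard operator norm. Breuillard's height
gap theorem~\cite[Theorem~1.2]{breuillard} provides an
$\varepsilon=\varepsilon(N)>0$ such that $\hat h(S)>\varepsilon$
whenever $S$ generates a non-amenable group that acts strongly
irreducibly. Our set $S$ has this property, by Zariski density.

The group $\Gamma$ preserves an $\Oc_k$-lattice, because $\Gamma_0$
does. So the finite places contribute nothing to the limit. Neither do
the real places at which $\Gb^\sigma(\R)$ is compact. Each of the
remaining $\ind(\Gamma)+1$ places contributes at most $cR/[k:\Q]$, by
Proposition~\ref{prop:growth}. Hence
$$
\varepsilon\,[k:\Q]\leq cR\,(\ind(\Gamma)+1),
$$
which completes the proof of part~(2).

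Now suppose also that $\ind(\Gamma)\leq r$. The $t_{ijl}$ are then
algebraic integers of bounded degree that satisfy~\eqref{eq:house}, so
there are finitely many possibilities for them. By
Proposition~\ref{prop:marking}(3), after conjugating $\Gamma$, the
marking belongs to a finite list that depends only on $n$, $R$ and
$r$. The conjugation can be done in $G$, which has index two in the
isometry group.

The marking determines $k$, hence it determines the two outer modules
in~\eqref{eq:order}. There are finitely many modules between them, so
there are finitely many possibilities for $\Oc_k[\Gamma]$ and for
$\Lambda(\Gamma)$.

Finally, an element $\gamma\in S$ is determined by the marking and the
numbers $\tr(\gamma\gamma_j)$. These numbers lie in $\Oc_k$ and
satisfy the bound~\eqref{eq:house}, so there are finitely many
possibilities for $S$. If $\Gamma=\Gamma_R(x)$, then $S$ generates
$\Gamma$. This proves part~(3).

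\subsection{The thin part}

Let $\mathrm{Sub}(G)$ be the space of closed subgroups of $G$, with
the Chabauty topology; it is compact and metrizable. We use the Borel
density theorem of~\cite[\S2]{7s}: for a conjugation invariant
probability measure on $\mathrm{Sub}(G)$, almost every subgroup is
either trivial or Zariski dense.

\begin{prop}\label{prop:thin}
  Let $\Gamma_i$ be lattices with $\varrho(\Gamma_i)\to\infty$. Then
  $v((X_i)_{\leq R_0})/v(X_i)\to 0$ for every $R_0>0$.
\end{prop}

\begin{pf}
  Let $\mu_i$ be the image of the invariant probability measure on
  $\Gamma_i\backslash G$ under the map $\Gamma_ig\mapsto
  g^{-1}\Gamma_ig$. Passing to a subsequence, we may assume that the
  $\mu_i$ converge weakly to an invariant probability measure $\mu$.

  Fix $o\in\H^n$. Let $\mathcal U_R$ be the set of closed subgroups
  whose elements that move $o$ by less than $R$ generate a Zariski
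  dense group. This means that some $m$ words in these elements are
  linearly independent, so $\mathcal U_R$ is open. We have
  $\mu_i(\mathcal U_R)=0$ as soon as $\varrho(\Gamma_i)>R$, hence
  $\mu(\mathcal U_R)=0$. Every Zariski dense closed subgroup lies in
  some $\mathcal U_R$. By the Borel density theorem, $\mu$ is the
  Dirac mass at the trivial subgroup.

  Let $Q=\{g\in G:d(o,go)\leq R_0\}$. Choose a symmetric open
  neighborhood $T$ of $1$ that contains no non-trivial subgroup, and
  such that $T^2\subset Q$. If a subgroup contains a non-trivial
  element of $Q$, then the first positive power of that element that
  is not in $T$ lies in the compact set $Q\setminus T$. The closed
  subgroups that meet $Q\setminus T$ form a closed set $\mathcal C$,
  which does not contain the trivial subgroup. Therefore
  $$
  \limsup\ \frac{v((X_i)_{\leq R_0})}{v(X_i)}=\limsup\mu_i(\mathcal C)\leq\mu(\mathcal C)=0.
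  $$
\end{pf}

\subsection{Cusp forms of weight two and three}

For $w=2,3$, let $S_w$ be the space of $\Gamma$-invariant holomorphic
sections of $K_{\H^n}^{\otimes w}$ that are square integrable over
$X$. By~\eqref{eq:cusp}, a local section $\varphi\, e^{\otimes w}$ is
square integrable near $D$ if and only if $\varphi$ extends
holomorphically and vanishes on $D$. Thus
\begin{equation}\label{eq:cuspforms}
  S_w=H^0\big(\overline{X}{}',\,w(K_{\overline{X}{}'}+D)-D\big)^{\Gamma/\Gamma'}.
\end{equation}
When $S_w\neq 0$, an orthonormal basis of $S_w$ defines a rational map
from $X$ to a projective space. We denote by $\omega_w$ the pull-back
of the Fubini--Study form, normalized to represent the hyperplane
class.

\begin{prop}\label{prop:bergman}
  For every $\delta>0$ there is an $R_0$, depending only on $n$ and
  $\delta$, such that the following holds for $w=2,3$. At every point
  of $X\setminus X_{\leq R_0}$, some element of $S_w$ is non-zero, and
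  $\omega_w\geq(1-\delta)\,w\,\omega$.
\end{prop}

\begin{pf}
  In the standard trivialization of the canonical bundle of the ball,
  the reproducing kernel for square integrable sections of
  $K_{\H^n}^{\otimes w}$ is
  $$
  \kappa(z,\zeta)=c_w\,(1-\langle z,\zeta\rangle)^{-w(n+1)},\qquad c_w>0.
  $$
  Its pointwise norm is a constant multiple of
  $\cosh(d(z,\zeta)/2)^{-w(n+1)}$, which is
  $O(e^{-(n+1)d(z,\zeta)})$. Balls of radius $t$ have volume
  $O(e^{nt})$, so the kernel is integrable. By the usual unfolding
  argument (see~\cite{godement}), the reproducing kernel of $S_w$ is
  the Poincar\'e series
  $$
  \kappa_\Gamma(z,\zeta)=\sum_{\gamma\in\Gamma}\kappa(\gamma z,\zeta)\,\det(d\gamma_z)^w.
  $$

  We may assume that the given point is the image of the center $o$ of
  the ball, and that $R_0>2$. The balls of radius one centered at the
  points $\gamma o$, $\gamma\neq1$, are disjoint, and they lie outside
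  the ball of radius $R_0-1$ centered at $o$. Comparing the sum with
  an integral, we get
  $$
  \sum_{\gamma\neq1}e^{-(n+1)d(o,\gamma o)}=O(e^{-R_0}),
  $$
  with a constant that depends only on $n$. Hence
  $\kappa_\Gamma-\kappa=O(e^{-R_0})$ for $z$ and $\zeta$ within
  distance one of $o$. By the Cauchy estimates, the same holds for the
  first and second derivatives at $(o,o)$. The result follows, since
  $$
  \omega_w=\frac{i}{2\pi}\partial\bar\partial\log\kappa_\Gamma(z,z)
  \quad\textrm{and}\quad
  w\,\omega=\frac{i}{2\pi}\partial\bar\partial\log\kappa(z,z).
  $$
\end{pf}

Cusp forms need not give holomorphic pluricanonical forms on a smooth
model of $X$. For that, they have to vanish to sufficiently high order
along the mirrors, the singular points and the cusps, and we have no
bound on the orders of the isotropy groups. The next proposition gets
around this. It shows that the product of a form of weight two and a
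form of weight three always has at least half the vanishing required
of a canonical form.

Assume that $S_2$ and $S_3$ are non-zero. Let
$\psi:\overline{X}{}'\to\overline X$ be the quotient by
$\Gamma/\Gamma'$, and define an effective $\Q$-divisor $B$ by
$$
K_{\overline{X}{}'}+D=\psi^*(K_{\overline X}+B).
$$
The pair $(\overline X,B)$ is log canonical, and it is Kawamata log
terminal away from $\psi(D)$ (see~\cite[Proposition~5.20]{km}).

Let $\pi:Y\to\overline X$ be a projective resolution on which the
rational maps given by $S_2$ and $S_3$ are morphisms. Let $M_2$ and
$M_3$ be the pull-backs of the hyperplane classes, and set
$M=M_2+M_3$. We compute all canonical divisors from one rational
$n$-form $\alpha$, and write
\begin{equation}\label{eq:P}
  P=\pi^*(K_{\overline X}+B)=K_Y+\sum_i(1-a_i)E_i,
\end{equation}
where the $E_i$ are distinct prime divisors. Then $a_i\geq0$, and
$a_i=0$ only if $\pi(E_i)\subset\psi(D)$. Both $M$ and $P$ are nef,
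and $P^n=v(X)$ by section~\ref{sec:compactification}.

\begin{prop}\label{prop:fixed}
  The classes $5P-M$ and $K_Y-(2M-9P)$ are represented by effective
  $\Q$-divisors.
\end{prop}

\begin{pf}
  A non-zero element $s\in S_w$ can be written as
  $\varphi\,\alpha^{\otimes w}$, where $\varphi$ is a rational
  function on $\overline X$. By~\eqref{eq:cuspforms}, the $\Q$-Cartier
  divisor $\dv(\varphi)+w(K_{\overline X}+B)$ is effective, and its
  support contains $\psi(D)$. Its pull-back to $Y$ is
  $$
  Z(s)=\dv(\varphi)+wP.
  $$
  So $Z(s)$ is effective, and its coefficient along $E_i$ is positive
  when $a_i=0$. By~\eqref{eq:P}, this coefficient is always congruent
  to $-wa_i$ modulo $\Z$. It is therefore at least $\lceil
  wa_i\rceil-wa_i$, and it is at least $1$ when $a_i=0$.

  Let $Z_w$ be the coefficientwise minimum of the divisors
  $Z(s)$. Then $wP$ is linearly equivalent to $M_w+Z_w$. So $5P-M$ is
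  represented by $Z_2+Z_3$, which proves the first claim.

  On the intervals $(0,\frac13]$, $(\frac13,\frac12]$,
  $(\frac12,\frac23]$ and $(\frac23,1)$, the function
  $\lceil2a\rceil+\lceil3a\rceil-5a$ is equal to $2-5a$, $3-5a$,
  $4-5a$ and $5-5a$ respectively. In each case it is at least
  $(1-a)/2$. Together with the bound for $a_i=0$, this gives
  $$
  2(Z_2+Z_3)\ \geq\ \sum_{a_i<1}(1-a_i)E_i\ \geq\ P-K_Y.
  $$
  The left hand side represents $10P-2M$, and the second claim
  follows.
\end{pf}

\subsection{The canonical volume}

We use the Diskant inequality of Boucksom, Favre and
Jonsson~\cite[Theorem~F]{bfj}. Let $M$ and $L$ be nef and big classes
on a smooth projective $n$-fold, and let $s$ be the largest number
such that $M-sL$ is pseudo-effective. Set
$$
\lambda=\frac{M^n}{L^n},\qquad u=\Big(\frac{M^{n-1}\cdot L}{L^n}\Big)^{1/(n-1)}.
$$
The inequality states that
\begin{equation}\label{eq:diskant}
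  (u-s)^n\leq u^n-\lambda.
\end{equation}

\begin{prop}\label{prop:volume}
  For every $\eta>0$ there are $\delta>0$ and $R_0$, depending only on
  $n$ and $\eta$, such that $v(X_{\leq R_0})\leq\delta\,v(X)$ implies
  $\cvol(X)\geq(1-\eta)\,v(X)$.
\end{prop}

\begin{pf}
  Let $0<\delta<1$, let $R_0$ be given by
  Proposition~\ref{prop:bergman}, and suppose that $v(X_{\leq
    R_0})\leq\delta\,v(X)$. Then $S_2$ and $S_3$ are non-zero, so we
  can use the notation of Proposition~\ref{prop:fixed}. The forms
  $\omega_w$ are smooth and semi-positive on $Y$, and $X$ and $Y$
  share a dense Zariski open set. Hence
  $$
  M^n=\int_Y(\omega_2+\omega_3)^n\ \geq\ (1-\delta)^n\,5^n\,v(X\setminus X_{\leq R_0})
  \ \geq\ (1-\delta)^{n+1}(5P)^n.
  $$

  We apply~\eqref{eq:diskant} with $L=5P$, so that
  $\lambda\geq(1-\delta)^{n+1}$. Since $L-M$ is effective and both
  classes are nef, we have $M^n\leq M^{n-1}\cdot L\leq L^n$, that is,
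  $\lambda^{1/(n-1)}\leq u\leq1$. It follows that
  $$
  s\geq\lambda^{1/(n-1)}-(1-\lambda)^{1/n}.
  $$
  So $s$ is bounded below by a function of $n$ and $\delta$ that tends
  to $1$ as $\delta\to0$.

  By Proposition~\ref{prop:fixed}, the class
  $$
  K_Y-(10s-9)P=\big(K_Y-(2M-9P)\big)+2(M-sL)
  $$
  is pseudo-effective. Adding a pseudo-effective class does not
  decrease the volume. For $s>9/10$ we therefore get
  $\cvol(X)\geq(10s-9)^n\,v(X)$, and it remains to take $\delta$ small
  enough.
\end{pf}

This completes the proof of Theorem~\ref{thm:main}.

\section{Equilateral triangle groups}\label{sec:triangle}

In this section $n=2$, and complex reflections are understood to fix a
complex line in $\H^2$. Theorem~\ref{thm:triangle} follows from the
last assertion of Theorem~\ref{thm:main}(3) and the next proposition.

\begin{prop}
  There is a constant $R$ with the following property. Let
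  $\Gamma\subset PU(2,1)$ be a lattice generated by a complex
  reflection $R_1$ and a regular elliptic element $J$ of order 3, and
  let $o\in\H^2$ be the fixed point of $J$. Then $\Gamma=\Gamma_R(o)$.
\end{prop}

\begin{pf}
  By discreteness, $R_1$ has some finite order $p$. Replacing it by
  another generator of $\langle R_1\rangle$, we may assume that its
  rotation angle is $2\pi/p$. It is enough to bound
  $\ell=d(o,R_1o)$. Note that $d(o,R_1^ao)\geq\ell$ for $0<a<p$.

  Suppose $\ell$ is large. Let $o'$ be the projection of $o$ onto the
  mirror of $R_1$, and let $\xi$ be the unit vector at $o$ pointing to
  $o'$. The points $o$, $o'$ and $R_1^ao$ lie in a complex line, where
  they form an isosceles triangle with apex $o'$ and base of length at
  least $\ell$. Its base angles are at most the angle of parallelism
  of $\ell/2$. So for $\ell$ large, the segment $[o,R_1^ao]$ makes an
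  angle at most $\pi/12$ with $\xi$.

  The eigenvalues of $J$ on $T_o\H^2$ are $e^{\pm2\pi i/3}$, so
  $J^{\pm1}\xi$ makes an angle $2\pi/3$ with $\xi$. Hence, for
  $0<a,a'<p$, the segments $[o,R_1^ao]$ and $[o,J^{\pm1}R_1^{a'}o]$
  make an angle at least $\pi/2$.

  Now take a reduced word in the free product $\langle
  R_1\rangle*\langle J\rangle$ that involves $R_1$. The images of $o$
  under its initial subwords are the vertices of a broken geodesic,
  with segments of length at least $\ell$ and angles at least
  $\pi/2$. The curvature is at most $-1/4$, so such a path cannot be
  closed once $\ell$ exceeds an absolute constant. In that case
  $\Gamma\simeq\Z/p\Z*\Z/3\Z$ is virtually free. This is impossible,
  because a lattice in $PU(2,1)$ has virtual cohomological dimension
  at least 3.
\end{pf}

\begin{thebibliography}{99}

\bibitem{7s}
M.~Abert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault, and I.~Samet.
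\newblock On the growth of $L^2$-invariants for sequences of lattices in Lie groups.
\newblock {\em Ann. Math. (2)}, 185:711--790, 2017.

\bibitem{andre}
Y.~Andr\'e.
\newblock Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part.
\newblock {\em Compos. Math.}, 82:1--24, 1992.

\bibitem{btcusps}
B.~Bakker and J.~Tsimerman.
\newblock The Kodaira dimension of complex hyperbolic manifolds with cusps.
\newblock {\em Compos. Math.}, 154:549--564, 2018.

\bibitem{btas}
B.~Bakker and J.~Tsimerman.
\newblock The Ax--Schanuel conjecture for variations of Hodge structures.
\newblock {\em Invent. Math.}, 217:77--94, 2019.

\bibitem{bku}
G.~Baldi, B.~Klingler, and E.~Ullmo.
\newblock On the distribution of the Hodge locus.
\newblock {\em Invent. Math.}, 235:441--487, 2024.

\bibitem{baldiullmo}
G.~Baldi and E.~Ullmo.
\newblock Special subvarieties of non-arithmetic ball quotients and Hodge theory.
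\newblock {\em Ann. Math. (2)}, 197:159--220, 2023.

\bibitem{bhh}
G.~Barthel, F.~Hirzebruch, and T.~H\"ofer.
\newblock {\em Geradenkonfigurationen und Algebraische Fl\"achen}.
\newblock Vieweg, Braunschweig, 1987.

\bibitem{bcdt}
M.~Belolipetsky, G.~Cosac, C.~D\'oria, and G.~Teixeira~Paula.
\newblock Geometry and arithmetic of semi-arithmetic Fuchsian groups.
\newblock {\em J. Lond. Math. Soc. (2)}, 111, 2025.

\bibitem{bfj}
S.~Boucksom, C.~Favre, and M.~Jonsson.
\newblock Differentiability of volumes of divisors and a problem of Teissier.
\newblock {\em J. Algebraic Geom.}, 18:279--308, 2009.

\bibitem{breuillard}
E.~Breuillard.
\newblock A height gap theorem for finite subsets of $GL_d(\overline{\Q})$ and nonamenable subgroups.
\newblock {\em Ann. Math. (2)}, 174:1057--1110, 2011.

\bibitem{chl}
W.~Couwenberg, G.~Heckman, and E.~Looijenga.
\newblock Geometric structures on the complement of a projective arrangement.
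\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 101:69--161, 2005.

\bibitem{deligne}
P.~Deligne.
\newblock Un th\'eor\`eme de finitude pour la monodromie.
\newblock In {\em Discrete groups in geometry and analysis}, Progr. Math. 67, pages 1--19. Birkh\"auser, 1987.

\bibitem{delignemostow}
P.~Deligne and G.~D. Mostow.
\newblock Monodromy of hypergeometric functions and non-lattice integral monodromy.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 63:5--89, 1986.

\bibitem{derauxabelian}
M.~Deraux.
\newblock Non-arithmetic ball quotients from a configuration of elliptic curves in an Abelian surface.
\newblock {\em Comment. Math. Helv.}, 93:533--554, 2018.

\bibitem{derauxklein}
M.~Deraux.
\newblock Non-arithmetic lattices and the Klein quartic.
\newblock {\em J. Reine Angew. Math.}, 754:253--279, 2019.

\bibitem{deraux3}
M.~Deraux.
\newblock A new nonarithmetic lattice in $PU(3,1)$.
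\newblock {\em Algebr. Geom. Topol.}, 20:925--963, 2020.

\bibitem{dpp}
M.~Deraux, J.~R. Parker, and J.~Paupert.
\newblock New nonarithmetic complex hyperbolic lattices II.
\newblock {\em Michigan Math. J.}, 70:133--205, 2021.

\bibitem{eg}
H.~Esnault and M.~Groechenig.
\newblock Cohomologically rigid local systems and integrality.
\newblock {\em Selecta Math.}, 24:4279--4292, 2018.

\bibitem{fhr1}
M.~Fr\c{a}czyk, S.~Hurtado, and J.~Raimbault.
\newblock Topological complexity of arithmetic locally symmetric spaces.
\newblock arXiv:2202.13940.

\bibitem{fhr2}
M.~Fr\c{a}czyk, S.~Hurtado, and J.~Raimbault.
\newblock Benjamini--Schramm convergence of arithmetic locally symmetric spaces.
\newblock arXiv:2602.01784.

\bibitem{godement}
R.~Godement.
\newblock S\'erie de Poincar\'e et Spitzenformen.
\newblock {\em S\'eminaire Henri Cartan}, 10, 1957--1958.

\bibitem{hirzabelian}
F.~Hirzebruch.
\newblock Chern numbers of algebraic surfaces: an example.
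\newblock {\em Math. Ann.}, 266:351--356, 1984.

\bibitem{hmy}
S.~Horinaga, Y.~Maeda, and T.~Yamauchi.
\newblock The Kodaira dimension of even-dimensional ball quotients.
\newblock arXiv:2507.22203.

\bibitem{kenyonsmillie}
R.~Kenyon and J.~Smillie.
\newblock Billiards on rational-angled triangles.
\newblock {\em Comment. Math. Helv.}, 75:65--108, 2000.

\bibitem{km}
J.~Koll\'ar and S.~Mori.
\newblock {\em Birational geometry of algebraic varieties}.
\newblock Cambridge University Press, 1998.

\bibitem{ma}
S.~Ma.
\newblock On the Kodaira dimension of orthogonal modular varieties.
\newblock {\em Invent. Math.}, 212:859--911, 2018.

\bibitem{maeda}
Y.~Maeda.
\newblock Reflective obstructions of unitary modular varieties.
\newblock arXiv:2204.01128.

\bibitem{maedaohara}
Y.~Maeda and K.~Ohara.
\newblock Finiteness of free algebras of modular forms on unitary groups.
\newblock arXiv:2505.13698.

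\bibitem{mila}
O.~Mila.
\newblock The trace field of hyperbolic gluings.
\newblock {\em Int. Math. Res. Not.}, 2021.

\bibitem{mok}
N.~Mok.
\newblock Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume.
\newblock In {\em Perspectives in analysis, geometry, and topology}, Progr. Math. 296, pages 331--354. Birkh\"auser, 2012.

\bibitem{mostow}
G.~D. Mostow.
\newblock On a remarkable class of polyhedra in complex hyperbolic space.
\newblock {\em Pacific J. Math.}, 86:171--276, 1980.

\bibitem{mumford}
D.~Mumford.
\newblock Hirzebruch's proportionality theorem in the non-compact case.
\newblock {\em Invent. Math.}, 42:239--272, 1977.

\bibitem{parkerpaupert}
J.~R. Parker and J.~Paupert.
\newblock Unfaithful complex hyperbolic triangle groups II: Higher order reflections.
\newblock {\em Pacific J. Math.}, 239:357--389, 2009.

\bibitem{rudin}
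W.~Rudin.
\newblock {\em Function theory in the unit ball of $\C^n$}.
\newblock Springer, 1980.

\bibitem{schmid}
W.~Schmid.
\newblock Variation of Hodge structure: the singularities of the period mapping.
\newblock {\em Invent. Math.}, 22:211--319, 1973.

\bibitem{ssw}
P.~Schmutz~Schaller and J.~Wolfart.
\newblock Semi-arithmetic Fuchsian groups and modular embeddings.
\newblock {\em J. Lond. Math. Soc. (2)}, 61:13--24, 2000.

\bibitem{simpson}
C.~T. Simpson.
\newblock Higgs bundles and local systems.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 75:5--95, 1992.

\bibitem{vinberg}
E.~B. Vinberg.
\newblock Rings of definition of dense subgroups of semisimple linear groups.
\newblock {\em Math. USSR Izv.}, 5:45--55, 1971.

\bibitem{wang}
H.-C. Wang.
\newblock Topics on totally discontinuous groups.
\newblock In {\em Symmetric spaces}, pages 459--487. Dekker, New York, 1972.

\bibitem{yu}
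C.~Yu.
\newblock A nonarithmetic lattice from a mirror in the Couwenberg--Heckman--Looijenga construction.
\newblock arXiv:2611.00270.

\end{thebibliography}
\end{document}
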